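\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sym}[2]{\left[\frac{#1}{#2}\right]}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title[Rank two bundles in characteristic two]{Rank Two Bundles on Fourfolds and Fivefolds in Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a smooth projective variety over an algebraically closed field $k$. If a section of a rank two vector bundle on $X$ vanishes in codimension two, then its zero scheme is a local complete intersection, and the determinant of its normal bundle extends to $X$. Few subvarieties have the second property. One may still ask which subvarieties occur as zero \emph{sets}, and which classes in $\CH^2(X)$ occur as second Chern classes.

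Both questions are well understood up to dimension three. Ferrand \cite{Fe} showed that every local complete intersection curve in $\PP^3$ carries a double structure which is the zero scheme of a section of a rank two bundle. For the Chern classes see \cite{Sch}, \cite{AR} and \cite{BP}. Ferrand's construction needs a nowhere vanishing section of a twist of the normal bundle, and on a surface there is usually none. From dimension four on, rank two bundles are notoriously scarce. In characteristic $0$ the Horrocks--Mumford bundle \cite{HM} is essentially the only known indecomposable one on $\PP^n$ with $n\geq 4$. Hartshorne \cite{Ha} conjectured that there are none for $n\geq 7$, and the conjecture is often stated for $n\geq 6$.

Prime characteristic, and characteristic $2$ in particular, is a source of exceptional objects in small codimension. Lauritzen \cite{La} obtained a variety on the boundary of Hartshorne's conjecture on complete intersections from a non-reduced parabolic subgroup scheme in characteristic $2$. Tango \cite{Ta} found a rank two bundle on $\PP^5$ in characteristic $2$, which is the pull-back of a homogeneous bundle along an inseparable map to the quadric \cite{Fa}. Kumar \cite{Ku} and Kumar, Peterson and Rao \cite{KPR} constructed families on $\PP^4$ in every prime characteristic and on $\PP^5$ in characteristic $2$. Ran and Rathmann \cite{RR} constructed examples on $\PP^2\times\PP^2$. Each of these constructions depends on the geometry of one particular variety.

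We show that in characteristic $2$ rank two bundles are abundant on \emph{every} smooth projective variety $X$ of dimension at most five. In \S\ref{multiple} we extend Ferrand's theorem to surfaces and threefolds (Theorem \ref{ferrand}):
\begin{quote}
\emph{Every local complete intersection $Z\subset X$ of codimension two is the zero set of a section of a rank two bundle. The zero scheme has cycle $12[Z]$.}
\end{quote}
In \S\ref{chern} we deduce that the Chern classes of rank two bundles on $X$ are subject to no restriction other than divisibility (Theorem \ref{all}):
\begin{quote}
\emph{For every $\gamma\in\CH^1(X)$ and every $\alpha\in\CH^2(X)$ there are infinitely many indecomposable rank two bundles with $c_1=24\gamma$ and $c_2=24^2\alpha$.}
\end{quote}
These bundles are unstable. Stable ones exist as well, once large multiples of the square of the hyperplane class may be added to $c_2$ (Theorem \ref{stable}). We know of no earlier existence theorem of this kind for rank two on arbitrary projective fourfolds or fivefolds, in any characteristic. The general results known to us, such as \cite{Kl} and \cite{Zh}, produce bundles whose rank is allowed to be as large as the dimension.

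Everything rests on the explicit local computation in \S\ref{model}. It provides a multiple structure which stays a local complete intersection as long as \emph{one of two} sections of rank two bundles on $Z$ is non-zero. On a threefold this is achieved by general position. For a linear subspace of $\PP^5$ the computation gives a bundle with the Chern classes of Tango's (Example \ref{tango}), and we claim no novelty for that case. What is new is that the same formula can be glued along an arbitrary $Z$. The plan of thickening $Z$ and then applying Serre's construction is Ferrand's.

We prove nothing in other characteristics, and we do not decide Hartshorne's conjecture. Theorem \ref{all} cannot be extended to dimension six without producing indecomposable rank two bundles on $\PP^6$.

\tableofcontents

\section{Preliminaries}

From now on $k$ is algebraically closed of characteristic $2$, so all signs are omitted from local formulas. We fix a smooth connected projective variety $X$ of dimension $n$, where $2\leq n\leq 5$. We also fix a very ample line bundle $\OO(1)$ and put $h=c_1(\OO(1))$. The absolute Frobenius morphism of a scheme is denoted $F$.

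By a \emph{local complete intersection of codimension two} we mean a non-empty closed subscheme $Z\subset X$ whose ideal is generated, at each point of $Z$, by a regular sequence of length two. It need not be reduced. Its cycle is denoted $[Z]$.

\subsection{Symbols}\label{symbols}

Let $Z\subset X$ be such a subscheme, with ideal $I$, and let $\HH=\HH^2_Z(\OO_X)$ be the local cohomology sheaf. Let $R=\OO_{X,z}$ for a point $z\in Z$. Call a pair $f,g\in R$ \emph{admissible} if $(f,g)$ has the same radical as $I_z$. An admissible pair is a regular sequence, and
$$
\HH_z=\varinjlim_t R/(f^t,g^t),
$$
where the transition maps are multiplication by $fg$ and are injective. The image of $r\in R/(f,g)$ in $\HH_z$ is written $\sym{r}{f,\,g}$. We need the following standard properties (see \cite[\S 7]{Li}).

\begin{itemize}
\item[(a)] The annihilator of $\sym{1}{f,\,g}$ is $(f,g)$.
\item[(b)] (Transformation law.) If $f,g$ and $f',g'$ are admissible and $\binom{f'}{g'}=A\binom{f}{g}$ for a $2\times 2$ matrix $A$ over $R$, then
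$$
\sym{r}{f,\,g}=\sym{r\det A}{f',\,g'}.
$$
\end{itemize}

An element of $\HH_z$ will be called \emph{simple} if it equals $\sym{1}{f,\,g}$ for some admissible pair. A unit multiple of a simple element is simple. It therefore makes sense to say that a section of $\HH\otimes L$ is simple at $z$, when $L$ is a line bundle.

\subsection{Serre's construction}

We use Serre's construction in the following form \cite[Theorem 1.1]{Ar}. Let $Y\subset X$ be a local complete intersection of codimension two with ideal $J$. Let $L$ be a line bundle on $X$ with $\det(J/J^2)\cong L|_Y$ and $\Ho^2(X,L)=0$. Then there is a rank two vector bundle $E$ with $\det E\cong L^{-1}$ and a section of $E$ with zero scheme $Y$. In particular $c_2(E)=[Y]$, and there is an exact sequence
\begin{equation}\label{serreseq}
0\to\OO_X\to E\to J\otimes L^{-1}\to 0 .
\end{equation}

\begin{lem}\label{serre}
Let $L$ be a line bundle with $\Ho^2(X,L)=0$. Suppose that $\xi\in\Ho^0(X,\HH\otimes L)$ is simple at every closed point of $Z$. Then the annihilator $J$ of $\xi$ defines a local complete intersection $Y$ with the same support as $Z$, and $Y$ is the zero scheme of a section of a rank two bundle $E$ with $\det E\cong L^{-1}$. If $L$ is ample, then $E$ is indecomposable.
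\end{lem}

\begin{proof}
Locally $\xi=\sym{1}{f,\,g}\otimes e$, where $e$ generates $L$, and then $J=(f,g)$ by (a). Suppose that also $\xi=\sym{1}{f',\,g'}\otimes e'$. Then $\binom{f'}{g'}=A\binom fg$ with $A$ invertible, and (a) and (b) give $e'\equiv(\det A)e$ modulo $J$. Hence the rules $f\wedge g\mapsto e$ glue to an isomorphism $\det(J/J^2)\cong L|_Y$, and Serre's construction applies.

If $E$ is a sum of two line bundles, then both components of the section are non-zero, because $Y$ is non-empty of codimension two. Their product is a non-zero section of $L^{-1}$. This is impossible when $L$ is ample.
\end{proof}

\subsection{General sections}\label{general}

Let $V$ be a vector bundle on a scheme $T$ of finite type over $k$, generated by a finite dimensional space of sections $W$. Let $\sigma_0$ be any section of $V$. Let $\Sigma$ be a closed subset of the total space of $V$ which has codimension at least $c$ in every fiber. For general $w\in W$, the set where $\sigma_0+w$ takes values in $\Sigma$ has codimension at least $c$ in every component of $T$. This follows by counting the dimension of the incidence variety in $T\times W$, and it holds in any characteristic.

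\section{The local model}\label{model}

In this section $R=\OO_{X,z}$ for a point $z\in Z$, not necessarily closed. We write $\m$ for the maximal ideal of $R$ and $I$ for $I_z$.

\subsection{A quadratic covariant}

For an admissible pair $f,g$ and for $a,b\in R$ put
$$
\eta_{f,g}(a,b)=\sym{a^2}{f,\,g^3}+\sym{ab}{f^2,\,g^2}+\sym{b^2}{f^3,\,g}.
$$
For a unit $u$ we have $\eta_{f,g}(ua,ub)=u^2\eta_{f,g}(a,b)$.

\begin{lem}\label{covariant}
Let $A\in\GL_2(R)$, $\binom{f'}{g'}=A\binom fg$ and $(a,b)=(a',b')A$. Then
$$
\eta_{f',g'}(a',b')=(\det A)^{-3}\,\eta_{f,g}(a,b).
$$
\end{lem}

\begin{proof}
The assertion is compatible with products of matrices. It is clear for diagonal matrices and for the transposition. Since $R$ is local, it remains to treat the case $f'=f+cg$, $g'=g$, in which $a'=a$ and $b'=b+ac$. From $f^3=(f^2+cfg+c^2g^2)f'+c^3g^3$ and the transformation law we get
$$
\sym{1}{f',\,g^3}=\sym{1}{f,\,g^3}+\sym{c}{f^2,\,g^2}+\sym{c^2}{f^3,\,g}.
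$$
Moreover $\sym{1}{f'^2,\,g^2}=\sym{1}{f^2,\,g^2}$ and $\sym{1}{f'^3,\,g}=\sym{1}{f^3,\,g}$. The result follows, since $a^2c+a(b+ac)=ab$ and $a^2c^2+(b+ac)^2=b^2$.
\end{proof}

Now let $x,y$ generate $I$ and put
$$
\theta_{x,y}=\sym{1}{x^4,\,y^4}.
$$
Suppose that $\binom{x'}{y'}=A\binom xy$, where $\delta=\det A$ is a unit. Let $A^{(2)}$ be the matrix obtained by squaring the entries of $A$. It carries $x^2,y^2$ to $x'^2,y'^2$ and has determinant $\delta^2$. Hence
\begin{equation}\label{change}
\begin{gathered}
\theta_{x',y'}=\delta^{-4}\theta_{x,y},\\
\eta_{x'^2,y'^2}(a',b')=\eta_{x^2,y^2}(a,b)\quad\text{if }\ \delta^3(a,b)=(a',b')A^{(2)}.
\end{gathered}
\end{equation}
In particular the submodule $I\theta_{x,y}$ of $\HH_z$ does not depend on $x,y$.

\begin{lem}\label{lifts}
The class of $\eta_{x^2,y^2}(a,b)$ modulo $I\theta_{x,y}$ depends only on the classes of $a$ and $b$ modulo $I$.
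\end{lem}

\begin{proof}
By symmetry it suffices to replace $a$ by $a+c$ with $c\in I$. Write $c^2=\lambda x^2+\mu y^2$. The change in $\eta$ is
$$
\sym{c^2}{x^2,\,y^6}+cb\,\theta_{x,y}=(\mu x^2+cb)\,\theta_{x,y}.\qedhere
$$
\end{proof}

\subsection{A criterion for simplicity}

\begin{prop}\label{key}
Let $x,y$ generate $I$, let $a,b\in R$ and let $B\in I$. Put
$$
\xi=\eta_{x^2,y^2}(a,b)+B\,\theta_{x,y}
=\sym{a^2}{x^2,\,y^6}+\sym{ab+B}{x^4,\,y^4}+\sym{b^2}{x^6,\,y^2}.
$$
Then $\xi$ is simple in each of the following cases.
\begin{itemize}
\item[(i)] One of $a,b$ is a unit.
\item[(ii)] $B\notin\m I$.
\end{itemize}
If $z$ is a generic point of $Z$ and {\rm(i)} holds, then the colength of the annihilator of $\xi$ is $12$ times that of $I$.
\end{prop}

\begin{proof}
(i) We may assume that $a$ is a unit. Put $u=ax^2+by^2$ and $v=a^{-1}y^2$. This pair is obtained from $x^2,y^2$ by a matrix of determinant $1$. By Lemma \ref{covariant} and the transformation law,
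$$
\xi=\sym{1}{u,\,v^3}+\sym{B}{u^2,\,v^2}=\sym{f}{u^2,\,v^3},\qquad\text{where }f=u+Bv.
$$
Since $B^2\in(x^2,y^2)=(u,v)$, we can write $B^2=\lambda u+\mu v$. Put $g=f+\lambda v^2$. Then $(g,v)=(u,v)$, so the pair $g,v^3$ is admissible. Expanding $fg=f^2+\lambda v^2f$ gives
$$
u^2=fg+(\mu+\lambda B)v^3 .
$$
Thus $u^2,v^3$ is obtained from $g,v^3$ by a matrix of determinant $f$, and
$$
\xi=\sym{1}{g,\,v^3}.
$$
At a generic point of $Z$ the colength of $(g,v^3)$ is three times that of $(g,v)=(x^2,y^2)$, hence twelve times that of $(x,y)$.

(ii) The element $B$ is a minimal generator of $I$. After a change of generators of determinant $1$ we may assume $B=x$. By \eqref{change} this only alters $a$ and $b$. Now
$$
\xi=\sym{G}{x^6,\,y^6},\qquad G=x^3y^2+a^2x^4+abx^2y^2+b^2y^4 .
$$
Put $c=a^2(x+ab)$ and
$$
P=x^2(x+ab)+b^2y^2,\qquad Q=y^4+cy^2+a^4x^2 .
$$
We claim that
\begin{equation}\label{matrix}
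\begin{pmatrix}x^6\\ y^6\end{pmatrix}
=\begin{pmatrix}P+b^2c&b^4\\ a^6&y^2+c\end{pmatrix}
\begin{pmatrix}P\\ Q\end{pmatrix}
\end{equation}
and that the determinant of this matrix is $G$. We shall use
$$
c^2=a^4x^2+a^6b^2,\qquad cP=a^2x^4+a^4b^2x^2+b^2cy^2 .
$$
The first row of \eqref{matrix} is the sum of
\begin{align*}
P^2&=x^6+a^2b^2x^4+b^4y^4,\\
b^2cP&=a^2b^2x^4+a^4b^4x^2+b^4cy^2,\\
b^4Q&=b^4y^4+b^4cy^2+a^4b^4x^2 .
\end{align*}
The second row follows from
$$
(y^2+c)Q=y^6+(a^4x^2+c^2)y^2+a^4x^2c=y^6+a^6P .
$$
The determinant is
$$
Py^2+cP+b^2cy^2+b^2c^2+a^6b^4=Py^2+a^2x^4=G .
$$
This proves the claim. Since $P,Q\in I$, equation \eqref{matrix} shows that the pair $P,Q$ is admissible. The transformation law now gives $\xi=\sym{1}{P,\,Q}$.
\end{proof}

\begin{example}\label{tango}
Let $X=\PP^5$ with homogeneous coordinates $x,y,a,b,w_1,w_2$. Let $Z$ be given by $x=y=0$ and put $B=w_1x+w_2y$. The expression $\xi$ in Proposition \ref{key} is homogeneous of degree $-6$, so it is a section of $\HH(-6)$. At each point of $Z$ one of $a,b,w_1,w_2$ is non-zero, so $\xi$ is simple everywhere. Lemma \ref{serre} gives a rank two bundle on $\PP^5$ with $c_1=6$ and $c_2=12$. These are the Chern classes of $T(2)$, where $T$ is Tango's bundle as normalized in \cite{Fa}.
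\end{example}

\section{Multiple structures}\label{multiple}

Let $Z\subset X$ be an arbitrary local complete intersection of codimension two. Its conormal bundle need not extend to any neighborhood of $Z$, so the formula of Proposition \ref{key} has no evident global meaning. However, by Lemma \ref{lifts} the ambiguity in its first summand has the same form as its second summand, and the proposition holds for every $B$. This allows us to glue the local formulas by Serre vanishing.

\subsection{Gluing}\label{gluing}

Put $C=I/I^2$, a rank two bundle on $Z$. Let $\KK\subset\HH$ be the coherent subsheaf given locally by $I\theta_{x,y}$. The annihilator $(x^4,y^4)$ of $\theta_{x,y}$ is contained in $I^2$. Hence $B\theta_{x,y}\mapsto B$ is a local isomorphism of $\KK|_Z$ with $C$. In particular $\KK|_Z$ is locally free of rank two.

Let $M$ be a line bundle on $X$ and let
$$
s\in\Ho^0\bigl(Z,\;F^*C\otimes M\otimes(\det C)^{-3}\bigr).
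$$
Choose local generators $x,y$ of $I$ and a local generator $e$ of $M$. Write
\begin{equation}\label{coords}
s=(a\,F^*x+b\,F^*y)\otimes e\otimes(x\wedge y)^{-3},
\end{equation}
where $a,b$ are lifted to local sections of $\OO_X$.

\begin{lem}\label{glue}
The local sections $\eta_{x^2,y^2}(a,b)\otimes e^2$ define a global section $\bar\eta(s)$ of $(\HH/\KK)\otimes M^2$.
\end{lem}

\begin{proof}
By Lemma \ref{lifts} the choice of the lifts $a,b$ is immaterial. If $e$ is multiplied by a unit $u$, then $a,b$ are multiplied by $u^{-1}$, and the local section does not change. Any other pair of generators of $I$ is locally of the form $\binom{x'}{y'}=A\binom xy$ with $\delta=\det A$ a unit. By \eqref{coords} the new coefficients can be lifted so that $\delta^3(a,b)=(a',b')A^{(2)}$. The local section is then unchanged by \eqref{change}.
\end{proof}

\subsection{Ferrand's theorem for surfaces and threefolds}

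\begin{thm}\label{ferrand}
Let $X$ be a smooth projective variety of dimension at most five over an algebraically closed field of characteristic $2$. Let $Z\subset X$ be a local complete intersection of codimension two. Let $M_0$ be a line bundle on $X$ and put $M=M_0(m)$. For all sufficiently large $m$ there is an indecomposable rank two vector bundle $E$ on $X$ with $\det E\cong M^{-2}$, and a section of $E$ whose zero scheme $Y$ has the same support as $Z$ and has cycle
$$
[Y]=12[Z].
$$
\end{thm}

\begin{proof}
Take $m$ so large that $M$ is ample, that $F^*C\otimes M\otimes(\det C)^{-3}$ and $\KK\otimes M^2$ are globally generated, and that
$$
\Ho^1(X,\KK\otimes M^2)=\Ho^2(X,M^2)=0 .
$$
Let $s$ be a general section as in \S\ref{gluing}, with zero set $\Gamma$. By \S\ref{general} the set $\Gamma$ has codimension at least two in $Z$. Since $\dim Z\leq 3$, we get $\dim\Gamma\leq 1$.

As $\Ho^1(X,\KK\otimes M^2)=0$, the section $\bar\eta(s)$ lifts to a section $\xi_0$ of $\HH\otimes M^2$. Cover $Z$ by finitely many affine open subsets $U$ of $X$, and on each of them fix $x,y,e,a,b$ as in \eqref{coords}. On $U$ we have
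$$
\xi_0=\bigl(\eta_{x^2,y^2}(a,b)+B_U\,\theta_{x,y}\bigr)\otimes e^2
$$
for some $B_U\in I(U)$.

Now put $\xi=\xi_0+\kappa$, where $\kappa\in\Ho^0(X,\KK\otimes M^2)$ is general. On $U$ the section $\xi$ has the same form as $\xi_0$, with $B_U$ replaced by an element $B$ such that
$$
B\,\theta_{x,y}\otimes e^2=B_U\,\theta_{x,y}\otimes e^2+\kappa .
$$
The restriction of $\KK\otimes M^2$ to $\Gamma\cap U$ is a rank two bundle on a scheme of dimension at most one, and it is generated by the sections $\kappa$. By \S\ref{general} the section above does not vanish anywhere on $\Gamma\cap U$. This means that $B\notin\m_zI_z$ for all $z\in\Gamma\cap U$. There are only finitely many $U$, so one $\kappa$ works for all of them.

Thus case (i) of Proposition \ref{key} applies at the points of $Z\setminus\Gamma$, and case (ii) applies at the points of $\Gamma$. Hence $\xi$ is simple everywhere, and Lemma \ref{serre} with $L=M^2$ gives $E$ and $Y$. No generic point of $Z$ lies in $\Gamma$, so $[Y]=12[Z]$ by the last assertion of Proposition \ref{key}.
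\end{proof}

\begin{example}
Every smooth surface in $\PP^4$ and every smooth threefold in $\PP^5$ is the zero set of a section of a rank two bundle. This includes the Segre threefold $\PP^1\times\PP^2\subset\PP^5$. With its reduced structure it is not such a zero scheme, since its canonical class is not a multiple of the hyperplane class.
\end{example}

\begin{example}
The number $12$ in Theorem \ref{ferrand} cannot be lowered. Suppose that the theorem holds with $\mu$ in place of $12$ for a plane in $\PP^4$ and $M=\OO(m)$. Then $E(m)$ has $c_1=0$ and $c_2=\mu-m^2$. By Riemann--Roch
$$
\chi(E(m))=2+\frac{c_2(c_2-35)}{12},
$$
so $12$ divides $c_2(c_2+1)$. Taking $m\equiv 0$ and $m\equiv 1$ modulo $12$, we see that $12$ divides both $\mu(\mu+1)$ and $\mu(\mu-1)$. Hence $12$ divides $\mu$.
\end{example}

\section{Chern classes}\label{chern}

Theorem \ref{ferrand} will realize twelve times a given class up to an uncontrolled multiple of $h^2$. We remove this multiple by a second application of the local model.

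\subsection{Representing cycles}

The following lemma is a variant of Kleiman's smoothing argument \cite{Kl}.

\begin{lem}\label{cycles}
For every $\alpha\in\CH^2(X)$ there are an integer $q>0$ and a local complete intersection $Z\subset X$ of codimension two such that $[Z]=\alpha+q^2h^2$ in $\CH^2(X)$.
\end{lem}

\begin{proof}
For a subvariety $V$ of codimension two we have $c_1(\OO_V)=0$ and $c_2(\OO_V)=-[V]$ \cite[Example 15.3.1]{Fu}. Hence there is a class $\tau\in K_0(X)$ of rank $0$ with $c_1(\tau)=0$ and $c_2(\tau)=\alpha$. These three properties are preserved when $\tau$ is tensored with a line bundle.

Write $\tau=[V_1]-[V_2]$ with vector bundles $V_1,V_2$. Choose a surjection $\OO(-i)^r\to V_2$, with kernel $V_3$. We are free to increase $r$. The Pell equation $(2r-1)^2-8t^2=1$ has infinitely many solutions, so we may assume that $r\geq 3$ and $\binom r2=t^2$ for an integer $t>0$. The bundle $V=(V_1\oplus V_3)(i)$ has class $r+\tau\cdot[\OO(i)]$. It therefore has rank $r$, and $c_1(V)=0$ and $c_2(V)=\alpha$.

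Take $l$ large and consider a general homomorphism $\OO^{r-1}\to V(l)$. By \S\ref{general} it has rank at most $r-2$ in codimension at least $2$. It has rank at most $r-3$ in codimension at least $6$, that is, nowhere. Near each point some minor of size $r-2$ is therefore invertible, so the degeneracy scheme $Z$ is locally defined by two equations. By \cite[Theorem 14.4]{Fu}
$$
[Z]=c_2(V(l))=\alpha+t^2l^2h^2 .
$$
For large $l$ this class has positive degree, so $Z$ is non-empty. Take $q=tl$.
\end{proof}

Apply Theorem \ref{ferrand} to this $Z$ with $M=\OO(N)$, and twist the resulting bundle by $\OO(N)$. For given $\alpha$ we obtain positive integers $q,N$ and a rank two bundle $E_\alpha$ with
\begin{equation}\label{first}
\det E_\alpha\cong\OO_X,\qquad c_2(E_\alpha)=12\alpha+(12q^2-N^2)h^2 .
\end{equation}

\subsection{Shifting the second Chern class}

When $Z$ is already the zero scheme of a section of a bundle, no gluing is needed, and we get control of the twist.

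\begin{lem}\label{shift}
Let $E$ be a rank two bundle with trivial determinant. Let $\sigma$ be a section of $E(j)$ whose zero scheme $Z$ is non-empty of codimension two. Let $m$ be an integer such that $(F^*E)(m+4j)$ and $E(2m+7j)$ are globally generated and $\Ho^2(X,\OO(2m))=0$. Then there is a rank two bundle $E'$ with
$$
\det E'\cong\OO_X,\qquad c_2(E')=12c_2(E)+(12j^2-m^2)h^2,
$$
which fits in an exact sequence
\begin{equation}\label{ext}
0\to\OO(m)\to E'\to J(-m)\to 0,
\end{equation}
where $J$ is the ideal of a subscheme with the same support as $Z$. If $m>0$, then $E'$ is indecomposable.
\end{lem}

\begin{proof}
Put $D=E^\vee(-j)\cong E(-j)$ and $M=\OO(m)$. The section $\sigma$ gives a surjection $D\to I$ onto the ideal of $Z$, and $D|_Z\cong I/I^2$. Since $\det D\cong\OO(-2j)$, we have
\begin{align*}
F^*D\otimes M\otimes(\det D)^{-3}&\cong(F^*E)(m+4j),\\
D\otimes M^2\otimes(\det D)^{-4}&\cong E(2m+7j).
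\end{align*}
Choose a general section $s$ of the first bundle and then a general section $w$ of the second. By \S\ref{general}, $s$ vanishes on $Z$ in codimension at least two, and $s$ and $w$ have no common zero on $Z$.

Let $e_1,e_2$ be a local basis of $D$, with images $x,y$ in $I$, and let $e$ be a local generator of $M$. Write
\begin{align*}
s&=(a\,F^*e_1+b\,F^*e_2)\otimes e\otimes(e_1\wedge e_2)^{-3},\\
w&=(w_1e_1+w_2e_2)\otimes e^2\otimes(e_1\wedge e_2)^{-4}.
\end{align*}
By \eqref{change} the expression
$$
\xi=\bigl(\eta_{x^2,y^2}(a,b)+(w_1x+w_2y)\,\theta_{x,y}\bigr)\otimes e^2
$$
is independent of $e_1,e_2$ and $e$. It is thus a global section of $\HH\otimes M^2$. By Proposition \ref{key} it is simple everywhere, and its annihilator $J$ defines a scheme with cycle $12[Z]$.

Lemma \ref{serre} gives a bundle with determinant $\OO(-2m)$ and second Chern class $12[Z]=12(c_2(E)+j^2h^2)$. It is indecomposable if $m>0$. Let $E'$ be its twist by $\OO(m)$. Then \eqref{ext} is the twist of \eqref{serreseq}, and $c_2(E')=12[Z]-m^2h^2$.
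\end{proof}

\subsection{Prescribed Chern classes}

\begin{thm}\label{all}
Let $X$ be a smooth projective variety of dimension $2\leq n\leq 5$ over an algebraically closed field of characteristic $2$. Let $\gamma\in\CH^1(X)$ and $\alpha\in\CH^2(X)$.
\begin{itemize}
\item[(i)] There are infinitely many pairwise non-isomorphic indecomposable rank two bundles on $X$ with trivial determinant and $c_2=144\alpha$.
\item[(ii)] There are infinitely many pairwise non-isomorphic indecomposable rank two bundles on $X$ with $c_1=24\gamma$ and $c_2=576\alpha$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Take $E_\alpha$, $q$ and $N$ as in \eqref{first}. For $t\geq 0$ define positive integers $m,j$ by
$$
m+j\sqrt{12}=(12q+N\sqrt{12})\,(7+2\sqrt{12})^t .
$$
Both $m$ and $j$ tend to infinity with $t$. Since $7^2-12\cdot 2^2=1$, we have
$$
m^2-12j^2=144q^2-12N^2 .
$$
For large $t$ the bundle $E_\alpha(j)$ is globally generated and its second Chern class has positive degree. A general section of it therefore has a non-empty zero scheme of codimension two. The other hypotheses of Lemma \ref{shift} also hold for large $t$. We get an indecomposable bundle $E'$ with trivial determinant and
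$$
c_2(E')=144\alpha+(144q^2-12N^2+12j^2-m^2)h^2=144\alpha .
$$
By \eqref{ext} the bundle $E'(-m)$ has a non-zero section. For a fixed bundle this bounds $m$. Hence infinitely many isomorphism classes occur as $t$ grows.

(ii) Apply (i) to the class $4\alpha-\gamma^2$ and twist by a line bundle of class $12\gamma$. The resulting bundles have $c_1=24\gamma$ and
$$
c_2=144(4\alpha-\gamma^2)+(12\gamma)^2=576\alpha .\qedhere
$$
\end{proof}

\subsection{Stable bundles}

Degrees and slope stability are taken with respect to $\OO(1)$.

\begin{thm}\label{stable}
Let $X$ be as in Theorem \ref{all}, with $3\leq n\leq 5$, and let $\alpha\in\CH^2(X)$. There is an integer $d_0$ such that, for every sufficiently large $j$, there is a stable rank two bundle on $X$ with trivial determinant and
$$
c_2=144\alpha+(12j^2+d_0)h^2 .
$$
\end{thm}

\begin{proof}
Take $E_\alpha$, $q$ and $N$ as in \eqref{first}. Since $n\geq 3$, Serre duality and Serre vanishing give an $l>0$ with $\Ho^2(X,\OO(-2l))=0$. Put $d=l\deg X$. Let $\pi:X\to\PP^n$ be a finite morphism with $\pi^*\OO(1)=\OO(1)$. Choose a finite set $S\subset X$ such that $\pi(S)$ lies on no hypersurface of degree at most $d$. The push-forward $\pi_*$ preserves the degree of a divisor, so no effective divisor on $X$ of degree at most $d$ contains $S$.

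For large $j$, the sections of $E_\alpha(j)$ which vanish on $S$ generate $E_\alpha(j)$ outside $S$. A general such section has a zero scheme $Z\supset S$ of codimension two. Apply Lemma \ref{shift} with $m=-l$, which is possible for large $j$. We get a bundle $E'$ with the required Chern classes, where $d_0=144q^2-12N^2-l^2$, and an exact sequence
$$
0\to\OO(-l)\to E'\to J(l)\to 0 .
$$
Suppose that $L\to E'$ is a non-zero homomorphism from a line bundle of degree at least $0$. It cannot factor through $\OO(-l)$, so the composite $L\to J(l)$ is non-zero. It defines an effective divisor in $|L^{-1}(l)|$ which contains the support of $Z$, hence $S$. This divisor has degree at most $d$, which is a contradiction. Hence $E'$ is stable.
\end{proof}

\end{document}
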